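# Long-time derivation of the damped and driven wave kinetic equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the cubic Schrödinger equation with dissipation and additive random forcing on a large torus of dimension $d\ge3$. For almost every flat torus we prove that the energy spectrum of the exact solution converges to the solution of the damped and driven wave kinetic equation, on the whole smooth lifespan of the latter. The forcing, the data and the kinetic time need not be small. The energies of the modes become independent and exponentially distributed. The proof makes the perturbation series summable by analytic continuation in the coupling.

## 1. Introduction

### 1.1. The problem

Write $e(x)=e^{2\pi ix}$ and $\mathbb Z^d_L=L^{-1}\mathbb Z^d$. Expand functions on $\mathbb R^d/L\mathbb Z^d$ as $u=L^{-d/2}\sum_{k\in\mathbb Z_L^d}u_k\,e(k\cdot x)$. The Zakharov–L'vov model of wave turbulence is

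$$
\partial_tu+i\omega u=-i\lambda T^{-1/2}|u|^2u-T^{-1}\gamma u+T^{-1/2}L^{-d/2}\sum_kb(k)\dot W_k(t)\,e(k\cdot x).\tag{1.1}
$$

Here $\omega(k)=\pi\,k\cdot Qk$ and $\gamma(k)\ge0$ act as Fourier multipliers. The positive definite matrix $Q$ describes the shape of the torus, and $T$ is the kinetic time. The $W_k$ are independent complex Wiener processes with $\mathbb E|W_k(t)|^2=2t$. We take $u_k(0)=\sqrt{\varphi_0(k)}\,g_k$, where the $g_k$ are independent complex Gaussians with $\mathbb E|g_k|^2=1$, independent of the noise. The choice $\varphi_0=0$ is allowed.

The basic prediction of the theory is that $\mathbb E|u_k(T\tau)|^2$ converges, as $L,T\to\infty$, to the solution of

$$
\partial_\tau\varphi=-2\gamma\varphi+2b^2+2\lambda^2\big(\mathcal K[\varphi,\varphi,\varphi]+\varphi\,\mathcal K[\varphi,1,\varphi]-2\varphi\,\mathcal K[1,\varphi,\varphi]\big),\qquad\varphi(0)=\varphi_0,\tag{1.2}
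$$

where

$$
\mathcal K[f_1,f_2,f_3](k)=\iint\delta(p\cdot Qq)\,f_1(k+p)f_2(k+p+q)f_3(k+q)\,dp\,dq .
$$

### 1.2. Previous results

Kuksin and Maiocchi [KM] studied the limit of vanishing forcing, damping and nonlinearity at fixed $L$, as a first step towards the turbulence limit. Dymov and Kuksin [DK], and Dymov, Kuksin, Maiocchi and Vlăduţ [DKMV], obtained kinetic approximations for truncations of the perturbation series at small coupling. They left exact solutions open.

The best result I know for exact solutions of (1.1) is due to Grande and Hani [GH]. It holds for $t\le L^{-\varepsilon}T$ and gives the first Picard iterate of (1.2). On that interval the effect of the collisions tends to zero. They leave the kinetic time open.

Without forcing and dissipation, Deng and Hani reached a small multiple of $T$ [DH1, DH2] and then the whole kinetic lifespan [DH3]. Their theorems concern $T\sim L^\kappa$ with $0<\kappa\le2$, and they identify $\kappa<d$ as the admissible range on generic tori. Collot and Germain [CG] showed, below the kinetic time, that generic non-rectangular tori give better bounds on the expansion.

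### 1.3. The result

Fix $d\ge3$ and $2<\kappa<d$, and put $T=L^\kappa$. Assume that $\gamma\ge0$ is smooth and

$$
|\partial^\beta\gamma|\le C_\beta(1+\gamma),\qquad c\langle k\rangle^\theta\le1+\gamma\le C\langle k\rangle^C,\qquad\theta>\frac{\kappa-2}{2d-2-\kappa}.\tag{1.3}
$$

Every $\theta\ge1$ qualifies, so ordinary viscosity and hyperviscosity are covered. The damping may vanish on an arbitrarily large ball, which allows an inertial range.

**Theorem.** *For Lebesgue-almost every positive definite $Q$ the following holds. Let $\gamma$ satisfy (1.3), let $\lambda\in\mathbb R$, and let $b$ and $\varphi_0\ge0$ be real Schwartz functions. Let $\tau_0>0$ be any time such that (1.2) has a solution $\varphi\in C([0,\tau_0];\mathcal S(\mathbb R^d))$. Let $\Omega_L$ be the event that (1.1) has a spatially smooth solution on $[0,\tau_0T]$. Then, as $L\to\infty$:*

1. *$\mathbb P(\Omega_L)=1-O(L^{-A})$ for every $A$.*
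2. *For any fixed positive integers $m_1,\dots,m_l$,*
$$
\mathbb E\Big[1_{\Omega_L}\prod_{i=1}^l|u_{k_i}(T\tau)|^{2m_i}\Big]-\prod_{i=1}^lm_i!\,\varphi(\tau,k_i)^{m_i}\longrightarrow0,
$$
*uniformly in $\tau\in[0,\tau_0]$ and in distinct $k_1,\dots,k_l\in\mathbb Z^d_L$.*

The case $l=m_1=1$ is the predicted convergence of the energy spectrum. There are two immediate consequences.

* **The spectrum is self-averaging.** For $F\in C_c(\mathbb R^d)$, the sum $L^{-d}\sum_kF(k)|u_k(T\tau)|^2$ converges in probability to $\int F\varphi(\tau)$.
* **Steady kinetic spectra are reached by the wave system.** If $\varphi$ is global and tends uniformly to $\varphi_\infty$, then the spectrum of (1.1) tends to $\varphi_\infty$ when first $L\to\infty$ and then $\tau\to\infty$.

The theorem does not cover the square torus, the iterated limit proposed in [KM], or invariant measures at fixed $L$. It does not prove a Kolmogorov–Zakharov law. In the present regime it reduces that question to the deterministic equation (1.2).

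### 1.4. Method

For large $\tau_0$ one cannot expect the expansion in $\lambda$ to converge. We replace $\lambda$ by a time-dependent coupling $a_\zeta(\tau)$, holomorphic in a disc $|\zeta|<R$ with $R>1$, such that $a_0=0$ and $a_1=\lambda$. We then expand in $\zeta$.

The leading diagrams sum to the solution of a closed Dyson system. We choose $a_\zeta$ so that this solution is bounded on the whole disc (§4). The sum of the other diagrams, up to order $(\log L)^2$, is small there (§§5–6). Cauchy's inequality then gives geometric decay of the terms of the expansion (§7). This yields an approximate solution and its linear stability (§8). Unlike [DH3], the proof uses no induction over time layers.

Several ideas come from elsewhere. The Dyson system is Kraichnan's direct interaction approximation. Skeletons, counting by vertex deletion and the special role of ladders are from [DH1], although we prove what we need. Conformal resummation is classical and underlies Barvinok's interpolation method. The use of Markov's polynomial inequality in §8 is in the spirit of the polynomial method of Chen, Garza-Vargas, Tropp and van Handel.

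**Notation.** We always take $L$ large. The constants $c,C>0$ may change from line to line and do not depend on $L$. Sums over momenta run over $\mathbb Z_L^d$. A *bounded ball* has radius $O(1)$ and arbitrary centre. We set

$$
\ell=\log L,\qquad D=L^dT^{-1/2},\qquad U=L^{1/2},\qquad Z=T^{1/2}/L,\qquad K=L^{d-1}T^{-1/2}.
$$

The condition on $\theta$ in (1.3) says that $K^\theta\ge ZL^c$.

## 2. Arithmetic

Define

$$
\rho(u)=L^{-d}\#\{q:|q|\le1,\ \operatorname{dist}(uQq,L\mathbb Z^d)\le1\},\qquad
I(q)=\big|\{|u|\le T:\operatorname{dist}(uQq,L\mathbb Z^d)\le1\}\big|.
$$

The term $q=0$ gives $\rho\ge L^{-d}$.

**Lemma 1.** *For almost every $Q$ and all large $L$,*

$$
\rho(u)\lesssim\langle u\rangle^{-d}\quad(|u|\le2U),\qquad\int_{U\le|u|\le T\ell}\rho(u)\,du\le L^{-c},\tag{2.1}
$$

$$
I(q)\le T^{1/2}L^{-c}\qquad(0<|q|\le K).\tag{2.2}
$$

*Proof.* For $|u|\le2U$ only the origin of $L\mathbb Z^d$ matters, which gives the first bound.

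For the others, take $Q$ uniformly distributed in a compact ball of positive definite matrices. For $q\neq0$, the vector $Qq/|q|$ and its direction have uniformly bounded densities. We show that the bounds fail with probability $O(L^{-c})$. After writing $q=q'/L$ with $q'\in\mathbb Z^d$, the same estimates with enlarged constants cover all $L$ in a dyadic interval at once. The Borel–Cantelli lemma then applies.

For $q\ne0$, the event $\operatorname{dist}(uQq,L\mathbb Z^d)\le1$ has probability $\lesssim L^{-d}+\min(1,|uq|^{-d})$. Since $d\ge3$, this gives $\mathbb E\rho(u)\lesssim L^{-d}+u^{-2}$. The integral in (2.1) therefore has mean $\lesssim T\ell L^{-d}+U^{-1}$, and Markov's inequality applies.

For (2.2), let $\mathcal T_q$ be the $1/L$-neighbourhood of the segment $[-T/L,T/L]\,Qq$. Then $I(q)\lesssim|q|^{-1}\#(\mathcal T_q\cap\mathbb Z^d)$. Suppose that $\mathcal T_q$ contains at least $M_q=T^{1/2-\varepsilon}|q|$ integer points. For small $\varepsilon$ we have $M_q\ge ZT^{-\varepsilon}\to\infty$.

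Let $E$ be the span of these points and $j$ its dimension. Let $H$ be the covolume of $E\cap\mathbb Z^d$ and $\Delta$ the diameter of $E\cap\mathcal T_q$. Blichfeldt's inequality says that a convex body whose lattice points affinely span $\mathbb R^j$ contains at most $j!\operatorname{vol}/H+j$ of them. Hence

$$
M_q\lesssim\Delta L^{1-j}/H,\qquad\Delta\lesssim T|q|/L .
$$

This excludes $j=d$ and gives $H\lesssim T|q|/(M_qL^j)$. Moreover, the angle between $Qq$ and $E$ is $\lesssim(L\Delta)^{-1}\lesssim(M_qHL^j)^{-1}$. For a given $E$ this has probability $\lesssim(M_qHL^j)^{j-d}$.

By Schmidt's theorem [S], there are $O(H^d)$ rational $j$-dimensional subspaces of covolume at most $H$. Summing over $E$ gives probability $\lesssim(T|q|/L^d)^jM_q^{-d}$. Summing over $0<|q|\le K$ and $1\le j<d$ gives $O(T^{d\varepsilon}Z^{-1})$, which is $O(L^{-c})$ for small $\varepsilon$. ∎

From now on $Q$ is fixed and satisfies Lemma 1.

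**Lemma 2.** *Let $\chi\in C_c^\infty$ and let $B$ be a bounded ball. Uniformly in $u\in\mathbb R$, $p_0,\xi\in\mathbb R^d$ and the centre of $B$,*

$$
L^{-2d}\sum_{q\in B}\Big|\sum_p\chi(p-p_0)\,e\big(p\cdot(uQq+\xi)\big)\Big|\lesssim\rho(u),\tag{2.3}
$$

$$
L^{-d}\Big|\sum_p\chi(p-p_0)\,e(u\,p\cdot Qp+p\cdot\xi)\Big|\lesssim\rho(2u)^{1/2}.\tag{2.4}
$$

*Proof.* By Poisson summation, the left side of (2.3) is

$$
\lesssim L^{-d}\sum_{j\in\mathbb Z^d}\langle j\rangle^{-d-1}\,\#\{q\in B:uQq+\xi\in j+[0,1)^d+L\mathbb Z^d\}.
$$

Split $B$ and the unit cube into $O(1)$ sets of diameter at most $1$, and take differences of solutions. This shows that each count is $\lesssim L^d\rho(u)$. For (2.4), take the squared modulus, call the two variables $p$ and $p+q$, and repeat the argument. ∎

**Lemma 3.** *Uniformly in $x\in\mathbb R$, $\xi\in\mathbb R^d$ and bounded balls $B,B'$:*

* (a) $\#\{(p,q)\in B\times B':|Tp\cdot Qq-x|\le1\}\lesssim D^2$.
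* (b) $\#\{p\in B:|T(p\cdot Qp+p\cdot\xi)-x|\le1\}\lesssim DL^{-c}$.
* (c) $\#\{p\in B:|Tp\cdot Qq-x|\le1\}\lesssim DL^{-c}$ *if $0<|q|\le K$.*

*Proof.* Majorize $1_{[-1,1]}$ by a multiple of a Fejér kernel, and majorize the balls by smooth cutoffs $\chi\geq 0$. The number of solutions of $|T\Phi-x|\le1$ is then $\lesssim T^{-1}\int_{|u|\le T}|\sum\chi\,e(u\Phi)|\,du$.

Part (a) follows from (2.3) and (2.1). For (b), use (2.4) and the bound $\int_{|u|\le T}\rho(2u)^{1/2}du\lesssim1+T^{1/2}L^{-c}$, which follows from (2.1) and Cauchy–Schwarz. For (c), take a Schwartz majorant $\chi$ with $\hat\chi$ supported in the unit ball. Poisson summation bounds the count by $CL^dI(q)/T$. ∎

## 3. Diagrams and the Dyson system

### 3.1. The expansion

Put $v_k(\tau)=e^{iT\tau\omega(k)+i\vartheta(\tau)}u_k(T\tau)$, where $\vartheta(0)=0$ and $\vartheta'=2\lambda D^{-1}\sum_k|u_k(T\tau)|^2$. Adapted rotations preserve the law of the noise. So, with new Wiener processes, (1.1) becomes

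$$
v=v_0+\mathcal I[\lambda\mathcal N(v)],\qquad\mathcal If(\tau)=\int_0^\tau e^{-\gamma(\tau-t)}f(t)\,dt.\tag{3.1}
$$

Here $v_0$ is the Gaussian solution of the linear equation, and

$$
\mathcal N(v)_k(t)=-iD^{-1}\sum_{p,q}\iota(p,q)\,e(Tt\,p\cdot Qq)\,v_{k+p}\bar v_{k+p+q}v_{k+q},\qquad\iota=1-1_{p=0}-1_{q=0}.
$$

Let $\|f\|_*^2=\sum_k\langle k\rangle^{2d+2}|f_k|^2$. For this norm, $\mathcal N$ is a real trilinear map of norm at most $L^C$. Thus (3.1) has a unique local solution. It continues, and stays spatially smooth, as long as $\|v\|_*$ stays bounded.

Let $a_\zeta(t)$ be a power series in $\zeta$ with real coefficients and no constant term. Define $v(\zeta)=\sum_{j\ge0}\zeta^jv_j$ as the formal solution of

$$
v(\zeta)=v_0+\mathcal I[a_\zeta\,\mathcal N(v(\zeta))],\tag{3.2}
$$

treating $\zeta$ as real. Each $v_j$ is a polynomial in $v_0,\bar v_0$ of degree at most $2j+1$. Put $v^+=\sum\zeta^jv_j$ and $v^-=\sum\zeta^j\bar v_j$.

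We use kernels that depend on $k$ and on two times. Products denote composition in time at fixed $k$, and $\top$ denotes transposition. Let

$$
G^0(t,s)=1_{t\ge s}e^{-\gamma(t-s)},\qquad\Xi=\varphi_0\,\delta(t)\delta(s)+\big(2b^2+2\eta\langle k\rangle^{-2d-2}\big)\delta(t-s).
$$

The covariance of $v_0$ is $C^0=G^0\Xi\,G^{0\top}$ with $\eta=0$. An auxiliary noise, corresponding to $\eta>0$, will be used in §8.

### 3.2. Diagrams

Fix a time $\tau$, momenta $k_1,\dots,k_{2m}$, and signs $\sigma_1,\dots,\sigma_{2m}$ with sum zero. By Wick's theorem, the formal series

$$
\mathbb E\prod_{i=1}^{2m}v^{\sigma_i}_{k_i}(\tau;\zeta_i)\tag{3.3}
$$

is a sum over *diagrams*. A diagram consists of $2m$ ordered ternary trees and a pairing of their leaves. The $i$th root has sign $\sigma_i$ and momentum $k_i$. A branching node of sign $\sigma$ and momentum $k$ has children of signs $\sigma,-\sigma,\sigma$ and momenta $k+p,\ k+p+q,\ k+q$. Paired leaves have opposite signs and equal momenta.

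We view a diagram as a graph whose *vertices* are the branching nodes. Each root is given an external parent at time $\tau$.

* Each vertex is joined to its parent by a *response edge*, with kernel $G^0(t_{\rm parent},t_{\rm child})$.
* Each pair of leaves gives a *correlation edge* between their parents, with kernel $C^0$.
* A vertex of sign $\sigma$ in tree $i$ carries the factor $-i\sigma D^{-1}a_{\zeta_i}(t)\,\iota(p,q)\,e(\sigma Tt\,p\cdot Qq)$.

The amplitude is the product of these factors, summed over the momenta and integrated over the vertex times in $[0,\tau_0]$.

Orient edges of sign $+$ towards the parent and edges of sign $-$ away from it. Then two edges enter and two leave each vertex, and momentum is conserved. The phase at a vertex equals $\exp iTt(\sum_{\rm out}\omega-\sum_{\rm in}\omega)$.

### 3.3. Summing the melons

A *melon* is a pair of vertices joined by three edges. Either all three are correlation edges, or exactly one is a response edge. In both cases, replacing the melon and its two outer edges by a single edge gives a smaller diagram.

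Distinct melons have no common vertex, so these reductions commute. Each diagram therefore reduces to a unique melon-free diagram, its *skeleton*. The diagrams with a given skeleton are obtained by replacing each edge, independently, by a piece that reduces to that edge. By induction on the number of reductions, such a piece is a string of melons whose inner edges are again such pieces. This decomposition is unique, because the connecting edges of the string are the bridges of the piece.

Let $\alpha=(i,\sigma)$ record a tree and a sign. Write $\bar\alpha=(i,-\sigma)$ and $a_\alpha=a_{\zeta_i}$. Let $G^\alpha$ and $C^{\alpha\beta}$ be the sums of the pieces that reduce to a response edge and to a correlation edge, respectively. In $C^{\alpha\beta}$ the indices describe the two leaves and have opposite signs. The decomposition above gives the *Dyson system*

$$
G^\alpha=G^0+G^0\Sigma^\alpha G^\alpha,\qquad C^{\alpha\beta}=G^\alpha(\Xi+\Pi^{\alpha\beta})G^{\beta\top},\tag{3.4}
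$$

where

$$
\begin{aligned}
\Sigma^\alpha(t,s)&=a_\alpha(t)a_\alpha(s)\big(2M^\sigma_{t-s}[C^{\alpha\bar\alpha},G^{\bar\alpha},C^{\alpha\bar\alpha}]-4M^\sigma_{t-s}[G^\alpha,C^{\bar\alpha\alpha},C^{\alpha\bar\alpha}]\big),\\
\Pi^{\alpha\beta}(t,s)&=2a_\alpha(t)a_\beta(s)\,M^\sigma_{t-s}[C^{\alpha\beta},C^{\bar\alpha\bar\beta},C^{\alpha\beta}],\\
M^\sigma_x[f_1,f_2,f_3](k)&=D^{-2}\sum_{p,q}\iota(p,q)^2\,e(\sigma Tx\,p\cdot Qq)\,f_1(k+p)f_2(k+p+q)f_3(k+q).
\end{aligned}
$$

Kernels inside brackets are evaluated at $(t,s)$.

The coefficients arise as follows. In $\Sigma$, the lower vertex is either the middle child of the upper one, with factor $(-i\sigma)(i\sigma)=1$, or one of its two outer children, with factor $(-i\sigma)^2=-1$. Each position admits two pairings. In $\Pi$ there are two pairings and the factor is $1$.

Thus (3.3) equals $\sum_S\mathcal A_S$, where $S$ runs over skeletons and $\mathcal A_S$ is the amplitude with edge kernels $G^\alpha$ and $C^{\alpha\beta}$. The system (3.4) makes sense for all $k\in\mathbb R^d$. It has a unique formal power series solution. Each kernel involves at most two of the couplings, so it is enough to solve it for $i\in\{1,2\}$.

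## 4. The Dyson system at complex coupling

Let $A$ be the Wiener algebra of Fourier transforms of $L^1(\mathbb R^d)$ functions. Fix $\psi\in C_c^\infty$ with $\sum_{z\in\mathbb Z^d}\psi(\cdot-z)=1$, and set

$$
\|f\|_z=\|\psi(\cdot-z)f\|_A,\qquad\|f\|_{X_w}=\sup_z\langle z\rangle^w\|f\|_z,\qquad\gamma_z=1+\gamma(z).
$$

Multiplication maps $X_0\times X_w$ boundedly to $X_w$. By (1.3), $\|e^{-x\gamma}\|_z\lesssim e^{-cx\gamma_z}$ for $0\le x\le\tau_0$.

For $w>d$ we have

$$
\|M_x^\sigma[f_1,f_2,f_3]\|_{X_w}\lesssim T\rho(Tx)\prod_i\|f_i\|_{X_w}.\tag{4.1}
$$

The same bound holds with $X_0$ for the output and for any one input.

To prove this, localize $f_i$ near $z_i$ and $k$ near $z$. Only terms with $|z-z_1+z_2-z_3|\lesssim1$ contribute. Insert cutoffs $\chi(p-z_1+z)\chi(q-z_3+z)$ and write the localized $f_i$ as superpositions of exponentials. The dependence on $k$ is then a pure exponential, and (2.3) bounds its coefficient. The $O(L^d)$ pairs with $\iota^2\ne1$ contribute $O(TL^{-d})\lesssim T\rho$. Summing over the $z_i$ gives both versions of (4.1).

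By (2.1), $\int_{|x|\le\tau_0}T\rho(Tx)\,dx\lesssim1$.

Let $\mathcal B_w$ be the Banach space of families $(G^\alpha,C^{\alpha\beta})$, with the supremum norm, such that:

* $G^\alpha$ is bounded in $X_0$ on $0\le s\le t\le\tau_0$, and is extended by zero;
* $C^{\alpha\beta}$ is bounded in $X_w$ on $[0,\tau_0]^2$;
* both are continuous on these domains in each seminorm $\|\cdot\|_z$.

We use two cases:

$$
w=7d+7,\ \ \eta=0;\qquad\text{and}\qquad w=2d+2,\ \ 0\le\eta\le\eta_0.\tag{4.2}
$$

**Proposition 4.** *There are $R>1$, $\eta_0>0$ and a family $a_\zeta\in C^1[0,\tau_0]$, all independent of $L$, with the following properties.*

* (a) *The family $a_\zeta$ is holomorphic near $\{|\zeta|\le R\}$ and real for real $\zeta$. Also $a_0=0$ and $a_1=\lambda$.*
* (b) *In both cases (4.2), the system (3.4) has a solution that is holomorphic near $\{|\zeta_1|,|\zeta_2|\le R\}$ and bounded in $\mathcal B_w$ uniformly in $L,\zeta_1,\zeta_2,\eta$.*
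* (c) *For $\zeta_1=\zeta_2=1$ and $\eta=0$, we have $C^{\alpha\beta}(\tau,\tau)\to\varphi(\tau)$ uniformly in $\tau$ and $k$.*

*Proof.* We seek a fixed point of the map $F_L(G,C)=(\tilde G,\tilde C)$, where

$$
\tilde G^\alpha=G^0+G^0\Sigma^\alpha G^\alpha,\qquad\tilde C^{\alpha\beta}=\tilde G^\alpha(\Xi+\Pi^{\alpha\beta})\tilde G^{\beta\top},
$$

and $\Sigma,\Pi$ are computed from $(G,C)$. This map is defined for any two bounded complex couplings.

**Step 1: couplings that are switched off.** Take $\eta=0$ and the couplings $\lambda1_{[0,t_1]}$ and $\lambda1_{[0,t_2]}$, with $t_1,t_2\in[0,\tau_0]$. Define

$$
\mathcal K^\sigma[f_1,f_2,f_3](k)=\int_0^\infty\!du\iint e(\sigma u\,p\cdot Qq)\,f_1(k+p)f_2(k+p+q)f_3(k+q)\,dp\,dq .
$$

For fixed $u$, the expression $T^{-1}M^\sigma_{u/T}$ is a Riemann sum for the inner integral. It converges in each seminorm $\|\cdot\|_z$, since translations are continuous in $A$. By (4.1) and (2.1), $\mathcal K^\sigma$ is bounded on the same spaces as $M^\sigma$. Also $\mathcal K^++\mathcal K^-=\mathcal K$. Put

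$$
S^\alpha=a_\alpha^2\big(2\mathcal K^\sigma[\varphi,1,\varphi]-4\mathcal K^\sigma[1,\varphi,\varphi]\big),\qquad P^{\alpha\beta}=2a_\alpha a_\beta\,\mathcal K[\varphi,\varphi,\varphi],
$$

and define $\mathcal U_\infty=(G_\infty,C_\infty)$ by

$$
G^\alpha_\infty(t,s)=\exp\int_s^t(S^\alpha-\gamma),\qquad C_\infty^{\alpha\beta}=G^\alpha_\infty\big(\Xi+P^{\alpha\beta}\delta(t-s)\big)G_\infty^{\beta\top}.
$$

This family is bounded in every $\mathcal B_w$, uniformly in $t_1,t_2$. The function $y(t)=C^{\alpha\beta}_\infty(t,t)$ solves

$$
y'=(S^\alpha+S^\beta-2\gamma)y+2b^2+P^{\alpha\beta},\qquad y(0)=\varphi_0 .
$$

By (1.2), $\varphi$ solves the same linear equation as long as $a_\alpha$ and $a_\beta$ are both switched on. So $C_\infty^{\alpha\beta}(t,t)=\varphi(t)$ at those times.

We claim that

$$
F_L(\mathcal U_\infty)\to\mathcal U_\infty\quad\text{in }\mathcal B_w.\tag{4.3}
$$

In $\int\Sigma^\alpha(t,s')G^\alpha_\infty(s',s)\,ds'$, substitute $u=T(t-s')$. By (4.1) and (2.1), the region $|u|>U_0$ contributes $O(1/U_0)+o(1)$. On $|u|\le U_0$ use the continuity of the kernels, their diagonal values $1$ and $\varphi$, and the convergence of the Riemann sums. The integral tends to $S^\alpha(t)G_\infty^\alpha(t,s)$ in each seminorm. The convergence is bounded, and it is uniform for $t$ away from $s,t_1,t_2$ and the endpoints.

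In the same way, $\int\Pi^{\alpha\beta}(t,s')G_\infty^\beta(s,s')\,ds'$ tends to $P^{\alpha\beta}(t)G_\infty^\beta(s,t)$. One more time integration gives (4.3) in each seminorm, uniformly in the two times.

Large $z$ contribute uniformly little. The error in $G$ is $O(1/\gamma_z)$, and the error in $C$ is bounded in $X_{w+1}$. This proves (4.3).

**Step 2: nearby couplings.** Let $B-1$ bound all the families $\mathcal U_\infty$. Consider the ball of radius $B$ in $\mathcal B_w$, and couplings bounded by $|\lambda|+1$.

Insert the weight $e^{-\Lambda\max(t,s)}$ in the norm. Every occurrence of $(G,C)$ in $F_L$ lies under a time integration in addition to the one that absorbs $T\rho$. So by (4.1), $F_L$ has Lipschitz constant $O(1/\Lambda)$ on the ball, uniformly in $L$. Fix $\Lambda$ so that this constant is at most $1/2$, and put $\varepsilon_0=e^{-\Lambda\tau_0}/2$.

Whenever $\|F_L(\mathcal U_\infty)-\mathcal U_\infty\|<\varepsilon_0$, the iterates of $\mathcal U_\infty$ stay in the ball and converge to the unique fixed point there. Its distance from $\mathcal U_\infty$ is $\lesssim\|F_L(\mathcal U_\infty)-\mathcal U_\infty\|$. As a locally uniform limit of iterates, it is holomorphic in the couplings.

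By (4.1), $F_L$ is also Lipschitz in the couplings for the $L^1$ norm, uniformly in $L$. When $w=2d+2$ it is Lipschitz in $\eta$. Apply (4.3) to a fine finite net of pairs $(t_1,t_2)$. We obtain $\varepsilon_1,\eta_0>0$ such that the fixed point exists for all large $L$, provided each coupling is within $\varepsilon_1$ in $L^1$ of some $\lambda1_{[0,t_i]}$.

**Step 3: the path.** Let $f(x)=(1+e^{-\Lambda'x})^{-1}$ and

$$
\mathsf a_y(t)=\lambda\,\frac{f(y-t)-f(-1-t)}{f(\tau_0+1-t)-f(-1-t)} .
$$

Then $\mathsf a_{-1}=0$ and $\mathsf a_{\tau_0+1}=\lambda$. For $y\in[-1,\tau_0+1]$ we have $|\mathsf a_y|\le|\lambda|$. If $\Lambda'$ is large, $\mathsf a_y$ is within $\varepsilon_1/2$ in $L^1$ of $\lambda1_{t\le y}$. So Step 2 applies for all $y$ in a thin open rectangle around this segment, symmetric about the real axis.

Let $\phi$ be the Riemann map from the unit disc onto the rectangle with $\phi(0)=-1$ and $\phi'(0)>0$. It is real on the real axis, and $\phi(x_0)=\tau_0+1$ for some $x_0\in(0,1)$. Take $a_\zeta=\mathsf a_{\phi(x_0\zeta)}$ and $1<R<1/x_0$. This gives (a) and (b). Part (c) follows from (4.3) with $t_1=t_2=\tau_0$. ∎

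## 5. The structure of skeletons

Consider a connected skeleton with $n\ge1$ vertices and $2m$ external edges. It has no triple edge, but it may have loops. Delete the external edges. From now on, degrees count only edges that have not been deleted.

To *clean* a graph is to delete all its bridges and then all isolated vertices. We call the components present after the bridges are deleted *blocks*. Those that are not isolated vertices are *pieces*. A piece is bridgeless, has degrees in $\{2,3,4\}$, and has a vertex of degree less than $4$.

Clean the graph. Then perform *moves* until nothing is left. A move selects a piece, deletes one vertex together with its edges, and cleans. The vertex is chosen by the first rule that applies:

1. a vertex of degree $2$;
2. a vertex of degree $3$ joined by a double edge to a vertex of degree $4$;
3. any vertex of degree $3$.

A move is a *rung* if it deletes a vertex $x$ of degree $3$ that is doubly joined to a vertex $y$ of degree $3$, and the cleaning deletes only $y$ and its third edge. We call the third edges of $x$ and $y$ the *exits* of the rung. After a rung we select the piece it leaves. If rule 3 then applies, we choose an endpoint of an exit.

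A *ladder* is a sequence of consecutive rungs $(x_1,y_1),\dots,(x_l,y_l)$ in which the exits of each rung but the last lead to the two vertices of the next.

**Lemma 5.** *Let $r$ be the number of moves by rule 1, and put $g=r+m-1$.*

* (a) *The number of isolated vertices deleted exceeds the number of degree-$3$ moves by $m-1$.*
* (b) *We have $g\ge1$. The rungs form at most $4g$ ladders, and at most $7g$ vertices lie outside them.*
* (c) *At most $C^n(Cn)^{Cg}$ connected skeletons have given $n$ and $g$.*

*Proof.* Suppose a vertex $x$ of degree $j\in\{2,3\}$ is deleted from a piece that is not a single loop. The piece is bridgeless, so $x$ has no loop and the rest stays connected. The blocks of the rest form a tree. Each block loses at least two half-edges, and the excesses over two add up to $j-2$. Hence:

> (∗) If $j=2$, every block loses two half-edges. If $j=3$, one block loses three and the others lose two.

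Let $n_3$ count the degree-$3$ moves and $n_0$ the isolated vertices. A degree-$j$ move lowers the cycle rank by $j-1$. So $n-m+1=r+2n_3$. Also $n=r+n_3+n_0$. This proves (a).

In the initial cleaning, each block loses a positive even number of half-edges, counting external ones. The excesses over two add up to $2m-2$. So at most $m-1$ vertices are isolated at that stage.

*Vertices isolated by rule 1.* Let $n_2(P)$ be the number of degree-$2$ vertices of a piece $P$, and let $\Psi=\sum_P(n_2(P)-3)_+$. Initially $\Psi\le m-1$. A degree-$3$ move occurs only when $n_2(P)=0$, so by (∗) it leaves $\Psi$ unchanged.

Suppose a rule-1 move in $P$ isolates $i$ vertices. By (∗) these had degree $2$, and each new piece gains at most two vertices of degree $2$. So the new pieces contribute at most $n_2(P)-1-i$ to $\Psi$, and $\Psi$ grows by at most $2-i$. Therefore rule-1 moves isolate at most $2r+m-1$ vertices in total.

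*Degree-$3$ moves.* By (∗), such a move isolates at most one vertex. By (a) and the last two bounds, at most $2r+m-1$ of them isolate none.

Suppose one vertex $y$ is isolated. If no piece were left, $x$ and $y$ would be joined by a triple edge, which is excluded. If exactly one piece is left, the move is a rung. Otherwise the number of pieces increases.

Only rule-1 moves lower the number of pieces, each by at most one. So the last case occurs at most $r$ times. For $m=1$ there is at least one initial piece, so $r\ge1$. Thus $g\ge1$ always. There are at most $4r+m-1\le4g$ moves that are not rungs. At most $r+2(3r+m-1)+m-1\le7g$ vertices lie outside the rungs.

*Consecutive rungs form a ladder.* A rung never arises from rule 2. Suppose that a rung in $P$ leaves the piece $P'$, that its exits end at $x',y'$, and that the next move is a rung $(x',y'')$. Then $P'$ has no vertex of degree $2$. So $x'\ne y'$, and both had degree $4$ in $P$.

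If $y''\ne y'$, then $y''$ had degree $3$ in $P$ and was doubly joined to $x'$. Rule 2 would then have applied in $P$. Hence $y''=y'$. Each maximal run of rungs is followed by another move, which proves (b).

For (c), the graph is determined by the number of other vertices, the ladder lengths, and a pairing of $O(g)$ half-edges. The skeleton is then determined by assigning, at each vertex, the four half-edges to the parent and the three children. This gives at most $24^n$ further choices. ∎

## 6. Skeletons are negligible

**Proposition 6.** *Fix $m$ and $C_0$, and use the kernels of Proposition 4. Sum over the connected skeletons with $2m$ roots and $1\le n\le C_0\ell^2$ vertices. Then, uniformly in $|\zeta_i|\le R$, $\eta$, $\tau$ and the $k_i$,*

$$
\sum_S|\mathcal A_S|\lesssim L^{-c}\langle k_1\rangle^{d+1-w}.
$$

*Proof.*

**Step 1: localization.** Insert $1=\sum_{z_e}\psi(k_e-z_e)$ on every edge $e$, and extract the factor $\langle z_e\rangle^{-w}$ from each correlation edge. Given the $z_e$ on the correlation edges, at most $C^n$ choices on the response edges contribute, as one sees by going up the trees. Also $k_1$ is a signed sum of leaf momenta, so $\langle k_1\rangle\le C^n\prod_{\rm corr}\langle z_e\rangle$.

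The extracted factors therefore sum to at most $C^n\langle k_1\rangle^{d+1-w}$. It remains to bound one localized amplitude, uniformly in the $z_e$. Each of its kernels is supported in a bounded ball and has $A$-norm $O(1)$.

Split each rung, whose two times we call $t,s$, into the *near* part $T|t-s|\le U$ and the *far* part $T|t-s|>U$. A *segment* is a maximal string of consecutive near rungs in a ladder.

**Step 2: Fourier expansion in time.** Write $G^0(t,s)=G^0(t-s)$. From (3.4),

$$
G=G^0+G^0(\Sigma+\Sigma G\Sigma)G^0,\qquad C=G^0(1+\Sigma G)(\Xi+\Pi)(1+\Sigma G)^\top G^{0\top}.
$$

Apart from a possible term $\psi(\cdot-z_e)G^0(t-s)$, each localized kernel thus has the form

$$
\iint G^0(t-t')\,G^0(\pm(s-s'))\,d\mathsf m(t',s').
$$

By (4.1), $\mathsf m$ is an $A$-valued measure of total variation $O(1)$.

Expand $G^0$ in a Fourier series on $[-\tau_0,\tau_0]$. By (1.3), its coefficient at frequency $\mu$ has $\|\cdot\|_z$-norm $\lesssim(\gamma_z+|\mu|)^{-1}$. Keep the frequencies $|\mu|\le\exp(\ell^4)$. The kernel becomes $\sum\hat K_e(k;\mu,\mu')\,e(\mu t+\mu's)$, with

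$$
\|\hat K_e(\cdot\,;\mu,\mu')\|_A\lesssim h_e(\mu,\mu'):=\frac{1_{\mu=-\mu'}}{\gamma_{z_e}+|\mu|}+\frac1{(\gamma_{z_e}+|\mu|)(\gamma_{z_e}+|\mu'|)}.
$$

We have $\sum h_e\le\ell^C$. Splitting the sum at $|\mu|=|x|/2$ also gives

$$
\sum_{\mu,\mu'}h_e(\mu,\mu')\,\langle x+\mu\rangle^{-1}\le\frac{\ell^C}{\gamma_{z_e}+|x|}.\tag{6.1}
$$

Make this replacement on every edge except those inside segments. On external edges, expand only the factor containing the vertex time. The discarded tail of $G^0$ has $L^2$ norm $O(e^{-\ell^4/2})$. So the amplitude changes by at most $L^{Cn}e^{-\ell^4/2}$. Since $n\lesssim\ell^2$, this is negligible even after summing over all skeletons and all near/far choices.

The time integral now factorizes over three kinds of *units*: vertices outside ladders, far rungs, and segments. Sums over momenta inside a unit are kept inside it. Take the absolute value of each unit, and bound the coefficients on the edges between units by $h_e$.

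We sum over momenta and frequencies in the reverse of the order of deletion in §5. Thus we must bound the sum over the edges deleted at each stage, uniformly in the variables on edges deleted earlier. The momentum of a bridge is fixed by conservation, so a bridge costs only $\ell^C$.

**Step 3: vertices outside ladders.** Since $a_\zeta$ is bounded in $C^1$, such a vertex has size

$$
\lesssim D^{-1}|\iota(p,q)|\,\langle Tp\cdot Qq-x\rangle^{-1},
$$

where $x$ is, up to sign, the sum of the frequencies at the vertex. The vectors $p,q$ lie in bounded balls. Passing from the counts in Lemma 3 to sums with this weight costs a factor $O(\ell)$, because there are only $O(L^{2d})$ terms.

An isolated vertex costs $O(D^{-1})$. At a degree-$3$ move, $(p,q)$ determines the new momenta, so the move costs $\ell^CD$ by Lemma 3(a).

A degree-$2$ move costs $\ell^CL^{-c}$. Indeed, for a loop, $\iota\ne0$ forces $p=q=0$, so there is one term. Otherwise the two known momenta fix one of $p+q$, $p-q$, $p$, $q$. In the first two cases Lemma 3(b) applies. By symmetry it remains to treat fixed $q$.

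* If $q=0$, then $\iota\ne0$ forces $p=0$.
* If $0<|q|\le K$, Lemma 3(c) applies.
* If $|q|>K$, the two new momenta differ by $q$. So one new edge has $\gamma_{z_e}\gtrsim K^\theta$. Apply (6.1) to it. Along some coordinate direction, $Tp\cdot Qq$ moves in steps $\gtrsim TK/L$. The cost is therefore at most
$$
\ell^CD^{-1}L^{d-1}\big(K^{-\theta}+L/(TK)\big)\le\ell^C\big(ZK^{-\theta}+T^{-1/2}\big)\lesssim\ell^CL^{-c}.
$$

**Step 4: coordinates on a rung.** Let the rung have vertices $x,y$ at times $t,s$. Let $k$ be the known momentum at $x$ and $k'$ the momentum of its exit. Then $k'$ determines the momentum of the other exit. Let $p$ be the momentum on one of the two parallel edges.

By §3.2, the phase of the rung is $e(u\Phi)$ with $u=T(t-s)$, times a unimodular factor that at fixed $s$ is independent of $p$ and $t$. There are two cases.

* (I) The parallel edges have opposite orientations. The second one has momentum $p+q$ with $q=\pm(k'-k)$. Then $\Phi=\pm p\cdot Qq$ plus a term independent of $p$.
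* (II) They have the same orientation. The second one has momentum $P-p$ with $P=k+k'$. Then
$$
\pm\Phi=(p-\tfrac P2)\cdot Q(p-\tfrac P2)-E(k'),\qquad E(k')=\tfrac14(k'-k)\cdot Q(k'-k).
$$

The product of the two factors $\iota$ equals $1$ except for $O(L^d)$ pairs $(k',p)$. Replacing it by $1$ costs $O(D^{-2}L^d)=O(TL^{-d})$.

Write the two kernels on the double edge, or their Fourier coefficients for a far rung, as superpositions of exponentials. This reduces the sum over $p$ to

$$
\Theta(k',u)=\sum_p\chi\cdot e(p\cdot\xi+u\Phi).
$$

Here $\xi$ is independent of $k'$, and $\chi$ is any smooth cutoff equal to $1$ on the ball containing $p$.

**Step 5: a far rung costs $\ell^CL^{-c}$.** Fix $s$, $\xi$ and the frequencies. It suffices to show that, for $|f|\le1$ supported in $U\le|u|\le T\tau_0$,

$$
L^{-2d}\sum_{k'}\Big|\int f(u)\,\Theta(k',u)\,du\Big|\lesssim L^{-c}.\tag{6.2}
$$

In case (I) this follows from (2.3) and (2.1).

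In case (II), choose $\chi$ to be a fixed function of $p-P/2$. This is possible because $P$ stays in a bounded ball. Restrict $k'$ to one of the $2^d$ classes modulo $2\mathbb Z_L^d$. Then $p-P/2$ runs over a fixed translate of the lattice. Up to a unimodular factor independent of $u$,

$$
\Theta(k',u)=W(u)\,e(\mp uE(k')),\qquad|W(u)|^2\lesssim L^{2d}\rho(2u),
$$

by (2.4). For any unimodular numbers $\epsilon_{k'}$,

$$
\int_{|u|\le T\tau_0}\Big|\sum_{k'}\epsilon_{k'}e(uE(k'))\Big|^2du\lesssim T\sum_{k',k''}\big\langle T(E(k')-E(k''))\big\rangle^{-2}\lesssim L^{2d}.
$$

The last step is Lemma 3(a), since $4(E(k')-E(k''))=(k'-k'')\cdot Q(k'+k''-2k)$. By duality and Cauchy–Schwarz, the left side of (6.2) is $\lesssim\big(\int_{U\le|u|\le T\tau_0}\rho(2u)\,du\big)^{1/2}$. Now use (2.1).

**Step 6: segments.** We show that for every $\delta>0$ and all large $L$, a segment of $l$ rungs costs at most $C_\delta\ell^C\delta^l$.

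Fix the times. By Lemma 2 and (2.1), a near rung summed over its exit momentum is

$$
\lesssim T\big(\rho(u)+\rho(2u)^{1/2}\big)\lesssim T\langle u\rangle^{-d/2}.
$$

Since $d\ge3$, the integral of this bound over $s$ is $O(1)$. One time $t_i$ remains for each rung.

The two vertices of a rung cannot be each other's parents. So each interior rung $i$ has a vertex whose parent lies in rung $i-1$ or rung $i+1$. We say that $i$ *points* to that rung, $i'$. Response kernels are causal, so $t_i\le t_{i'}+2U/T$.

Cut the segment into groups of $l_0$ consecutive rungs and a remainder. In each group keep only the constraints from its interior rungs. If two of these point to each other, the admissible times of the group have volume $O_{l_0}(U/T)$. Otherwise the interior rungs first point left and then point right. In that case at least $l_0/2$ of the times are ordered, up to errors $2U/T$.

So each group has volume at most $\tau_0^{l_0}/\lfloor l_0/2\rfloor!+o(1)$. Taking $l_0$ large, and then $L$ large, absorbs the constant per rung and proves the claim.

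**Step 7: summation.** Let $J\ge(n-7g)/2$ be the number of rungs, and suppose that $j$ of them are far. There are at most $4g+j$ segments and $O(g+j)$ expanded edges.

Each rung accounts for one degree-$3$ move and one isolated vertex. So by Lemma 5(a), the powers of $D$ in Step 3 multiply to $D^{-(m-1)}$. Together with the $r$ degree-$2$ moves this gives a factor $L^{-cg}$. The localized amplitude is therefore at most

$$
\sum_j\binom Jj(C_\delta\ell^CL^{-c})^{g+j}\,\delta^{J-j}\le(C_\delta\ell^CL^{-c})^g(2\delta)^J .
$$

By Step 1, Lemma 5(c) and $n\lesssim\ell^2$,

$$
\sum_S|\mathcal A_S|\lesssim\langle k_1\rangle^{d+1-w}\sum_{g\ge1}\sum_{n\ge1}(C\delta^{1/2})^n\,(C_\delta\ell^CL^{-c})^g,
$$

where $C$ does not depend on $\delta$. Choose $\delta$ with $C\delta^{1/2}\le1/2$. ∎

## 7. Moments of the expansion

Use the family $a_\zeta$ of Proposition 4 in (3.2), and put

$$
N=\lfloor\ell^2\rfloor,\qquad V_\zeta=\sum_{j\le N}\zeta^jv_j,\qquad V=V_1 .
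$$

Let $\mathcal F(\zeta_1,\dots,\zeta_{2m})$ be the sum of $\mathcal A_S$ over the skeletons whose components have at most $2mN$ vertices each. It is holomorphic near the closed polydisc of radius $R$.

By formal uniqueness, the Taylor series of the kernels in Proposition 4 are the series of §3.3. A skeleton with $n$ vertices vanishes to total order at least $n$ at the origin. So the Taylor coefficients of $\mathcal F$ of degree at most $N$ in each variable agree with those of (3.3).

Amplitudes factorize over components. By Proposition 6,

$$
\mathcal F=\sum_{\text{pairings}}\ \prod_{\{i,i'\}}1_{k_i=k_{i'}}\,C^{(i,\sigma_i)(i',\sigma_{i'})}(k_i;\tau,\tau)+O\big(L^{-c}\langle k_1\rangle^{d+1-w}\big),
$$

where the pairings match roots of opposite signs. In particular $|\mathcal F|\lesssim\langle k_1\rangle^{d+1-w}$. Cauchy's inequality in the two cases (4.2) gives, for $j\le N$,

$$
\mathbb E|v_{j,k}(\tau)|^4\lesssim R^{-4j}\langle k\rangle^{-6d-6}\qquad(\eta=0),\tag{7.1}
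$$

$$
\mathbb E|v_{j,k}(\tau)|^2\lesssim R^{-2j}\langle k\rangle^{-d-1}\qquad(0\le\eta\le\eta_0).\tag{7.2}
$$

It also shows that the moments of $V$ equal $\mathcal F(1,\dots,1)+O(R^{-N})$. By Proposition 4(c), for $\eta=0$,

$$
\mathbb E\prod_{i=1}^l|V_{k_i}(\tau)|^{2m_i}=\prod_{i=1}^lm_i!\,\varphi(\tau,k_i)^{m_i}+o(1),\tag{7.3}
$$

uniformly in $\tau$ and in distinct $k_i$.

## 8. The exact solution

Fix $A>0$ and $1<R_1<R$. In this section the exponents $C$ may depend on $A$. Note that $R_1^{-N}$ is smaller than any negative power of $L$.

### 8.1. The residual

Put

$$
Y(\tau)=\sup_t\|v_0(t)\|_*+\sum_{j=1}^NR_1^j\|v_j(\tau)\|_* .
$$

The modes of $v_0$ are Ornstein–Uhlenbeck processes, so $\mathbb EY(0)^4\le L^C$. By (7.1) and Minkowski's inequality, $\mathbb E\int_0^{\tau_0}Y^4\le L^C$. By (3.2),

$$
Y(\tau)\le Y(\tau')+L^C\int_{\tau'}^\tau Y^3\qquad(\tau'\le\tau).
$$

Suppose that $Y(0)\le y$ and that $Y$ reaches $2y$. Then $Y$ spends a time at least $L^{-C}y^{-2}$ in $[y,2y]$, so $\int Y^4\ge L^{-C}y^2$. Taking $y$ to be a large power of $L$, we get $\sup Y\le L^C$ with probability $1-O(L^{-A})$.

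On this event, the norms of the Taylor coefficients of $a_\zeta\mathcal N(V_\zeta)$, weighted by $R_1^j$, have sum at most $L^C$. The polynomial $V_\zeta$ solves (3.2) up to order $N$. Hence

$$
V=v_0+\mathcal I[\lambda\mathcal N(V)-f_0],\qquad\sup_\tau\|f_0\|_*\le L^CR_1^{-N}.\tag{8.1}
$$

### 8.2. The linearized equation

Let $\mathfrak h$ and $\mathfrak h_0$ be the real Hilbert spaces of $L^2$ functions on $[0,\tau_0]$ with values in the spaces with norms $\|\cdot\|_*$ and $(\sum_k|\cdot|^2)^{1/2}$, respectively. Define $J_j:\mathfrak h\to\mathfrak h_0$ by letting $J_jf$ be the derivative of $v_j$ with respect to $v_0$ in the direction $\mathcal If$. We claim that

$$
\mathbb E\|J_j\|_{\rm HS}^2\lesssim L^d(j+1)^3R^{-2j}\qquad(j\le N).\tag{8.2}
$$

Let $\xi$ be an independent white noise on $\mathfrak h$, and replace $v_0$ by $v_0+\sqrt\eta\,\mathcal I\xi$. This produces exactly the term with $\eta$ in $\Xi$. The gradient of $v_j$ with respect to $\xi$ is $\sqrt\eta\,J_j$.

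By the Hermite expansion, a Gaussian polynomial $F$ of degree at most $2j+1$ satisfies $\mathbb E\|\nabla F\|^2\le(2j+1)\mathbb E|F|^2$. Let $P(\eta)$ be the mean of any finite partial sum of $\|J_j\|^2_{\rm HS}$ for the perturbed field. By (7.2),

$$
0\le\eta P(\eta)\lesssim L^d(j+1)R^{-2j}\qquad(0\le\eta\le\eta_0).
$$

The function $\eta P(\eta)$ is a polynomial of degree at most $2j+1$. Markov's inequality, $\max|p'|\le2(\deg p)^2\eta_0^{-1}\max|p|$ on $[0,\eta_0]$, bounds its derivative at zero. That derivative is $P(0)$, which proves (8.2).

Return to $\eta=0$. There is an event $\Omega'$ of probability $1-O(L^{-A})$ on which

$$
\sup Y+\sum_{j\le N}R_1^j\|J_j\|\le L^C .
$$

We work on $\Omega'$. Write $a_\zeta\,d\mathcal N(V_\zeta)=\sum_i\zeta^i\mathcal L_i$, and let $\mathcal L=\sum_i\mathcal L_i=\lambda\,d\mathcal N(V)$. Then $\sum_iR_1^i\|\mathcal L_i\|_{\mathfrak h\to\mathfrak h}\le L^C$.

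Differentiating (3.2) and summing the formal Neumann series gives

$$
\sum_j\zeta^jJ_j=\mathcal I+\Big(\sum_j\zeta^jJ_j\Big)\Big(\sum_i\zeta^i\mathcal L_i\Big)\mathcal I\quad\text{modulo }\zeta^{N+1}.
$$

So $\mathcal J=\sum_{j\le N}J_j$ satisfies

$$
\mathcal J=\mathcal I+\mathcal J\mathcal L\mathcal I-\mathcal E\mathcal I,\qquad\mathcal E=\sum_{j\le N,\ i+j>N}J_j\mathcal L_i,\qquad\|\mathcal E\|_{\mathfrak h\to\mathfrak h_0}\le L^CR_1^{-N}.
$$

Let $h=\mathcal I(\mathcal Lh+f)$ with $f\in\mathfrak h$. Applying the last identity to $\mathcal Lh+f$ gives $h=\mathcal Jf+\mathcal Eh$. Thus

$$
\|h\|_{\mathfrak h_0}\le L^C\|f\|_{\mathfrak h}+L^CR_1^{-N}\|h\|_{\mathfrak h}.
$$

By (1.3), the operator $\mathcal I$ has norm $O(K_1^{-\theta})$ on the modes $|k|>K_1$. Take $K_1$ to be a power of $L$ so large that this norm times $\|\mathcal L\|$ is at most $1/2$. Then

$$
\|h\|_{\mathfrak h}\le L^C\|h\|_{\mathfrak h_0}+\tfrac12\|h\|_{\mathfrak h}+\|f\|_{\mathfrak h}.
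$$

The last two inequalities give $\|h\|_{\mathfrak h}\le L^C\|f\|_{\mathfrak h}$. Inserting this in the equation for $h$, we obtain

$$
\sup_\tau\|h(\tau)\|_*\le L^C\|f\|_{\mathfrak h}.\tag{8.3}
$$

By causality, (8.3) also holds on each interval $[0,\tau_1]\subset[0,\tau_0]$.

### 8.3. Proof of the theorem

Let $v$ be the maximal solution of (3.1), and put $h=v-V$. By (8.1), $h=\mathcal I(\mathcal Lh+f)$, where $f$ is $f_0$ plus terms quadratic and cubic in $h$. On $\Omega'$, as long as $\|h\|_*\le1$, (8.3) gives

$$
\sup_{[0,\tau_1]}\|h\|_*\le L^C\Big(R_1^{-N}+\sup_{[0,\tau_1]}\|h\|_*^2\Big).
$$

Since $h(0)=0$, a continuity argument shows that $v$ exists on $[0,\tau_0]$ and that

$$
\sup_{[0,\tau_0]}\|v-V\|_*\le2L^CR_1^{-N}.
$$

Thus $\Omega'\subset\Omega_L$. As $A$ is arbitrary, part 1 follows.

On $\Omega'$, the products of moduli in part 2 differ by $o(1)$ for $v$ and for $V$. By (7.3) and Cauchy–Schwarz, the complement of $\Omega'$ contributes $o(1)$ to the moments of $V$.

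The nonlinearity conserves $\sum_k|v_k|^2$. Itô's formula with a stopping argument therefore gives

$$
\mathbb E\Big[1_{\Omega_L}\Big(\sum_k|v_k(\tau)|^2\Big)^p\Big]\lesssim_pL^{dp}.
$$

So $\Omega_L\setminus\Omega'$ contributes $O(L^{d(m_1+\dots+m_l)-A/2})$ to the moments of $v$, which is $o(1)$ for large $A$. Since $|v_k(\tau)|=|u_k(T\tau)|$, part 2 follows from (7.3). ∎
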